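\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\Res}{\operatorname*{Res}}
\def\ii{{\rm i}}
\def\dd{{\rm d}}
\def\R{\mathbb R}
\def\B{\mathcal B}
\def\I{\mathcal I}
\def\E{\mathcal E}
\def\Z{\mathcal Z}
\def\M{\mathsf M}
\def\C{\mathsf C}
\def\tO{\widetilde O}
\def\tm{\tilde\mu}
\def\tl{\tilde\ell}
\def\tz{\tilde\zeta}
\def\tr{\tilde\rho}
\def\w{\omega}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Topological Expansion for the Spectral Traces\\ of Quantum Mirror Curves}

\bigskip
{\bf Abstract}
\end{center}
The quantized mirror curve of a toric Calabi--Yau threefold has a Fredholm determinant, whose Taylor coefficients are called fermionic spectral traces. Mari\~no--Zakany and Codesido--Grassi--Mari\~no conjectured that their 't~Hooft expansion is the genus expansion of the topological string in the conifold frame. We prove this to all orders, for every Newton polygon with an interior lattice point and all positive 't~Hooft parameters. The proof rests on the quadratic loop equation for Cauchy interactions \cite{BPF}.

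\tableofcontents

\section{Introduction}

The topological recursion \cite{EO} arose as the solution of the loop equations of matrix models. Applied to the mirror curve of a toric Calabi--Yau threefold, it gives the Gromov--Witten potentials \cite{BKMP,EO2,FLZ}, but only as a formal series in the string coupling. Grassi, Hatsuda and Mari\~no \cite{GHM} proposed to realize this series through the operator obtained by quantizing the curve. The Taylor coefficients $Z(N)$ of its Fredholm determinant are well defined positive numbers. It was conjectured in \cite{MZ} for curves of genus one, and in \cite{CGM} for any genus, that
\begin{equation}\label{conj}
\log Z(N)\sim\sum_{h\ge0}\hbar^{2-2h}\mathcal F^{(h)}(N/\hbar),\qquad \hbar\to\infty,\quad N/\hbar\ \text{fixed},
\end{equation}
up to terms independent of $N$. Here the $\mathcal F^{(h)}$ are the free energies in the {\it maximal conifold frame}, that is, the invariants of the mirror curve computed with the vanishing cycles as $\mathcal A$-cycles.

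Work on (\ref{conj}) has relied on the special operators whose inverse has an explicit kernel \cite{KM}. For these, the first coefficients were checked at small $N/\hbar$ in \cite{MZ,KMZ,CGM}. The planar limit was solved for local $\mathbb P^1\times\mathbb P^1$ in \cite{KMZ}, and for a family of genus one curves by Zakany \cite{Za}, who posed the problem of deriving the recursion. The closest rigorous all-order result is due to Brini \cite{Br}. He obtains the conifold free energies of local $\mathbb P^2$ from a different, auxiliary ensemble at small coupling, and leaves its agreement with $Z(N)$ as an expectation.

Here we prove (\ref{conj}) for all polygons; the precise statement is Theorem \ref{main}. We neither use nor prove the exact formula for the determinant proposed in \cite{GHM,CGM}.

The central idea comes from the solution of the formal Cauchy two-matrix model by Bertola and Prats Ferrer \cite{BPF}. When the loop equations of the different species are added, the Cauchy interaction terms recombine into products of resolvents. The result says that a sum of squares over the sheets has no cut, and this gives the recursion. We show that $Z(N)$ is always a Cauchy model, with species labelled by lattice points of the polygon. The interaction within one species is that of Kostov \cite{Ko}.

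The species on the boundary of the polygon have infinitely many particles, which fill half-lines. The expansion theorems of \cite{BG,BGK} therefore do not apply, and the loop equations need boundary conditions at infinity. We derive these from an exponential decay of correlations.

Section \ref{sModel} rewrites the traces as a gas in a strip.\\
Section \ref{sCurve} builds its equilibrium measure from the mirror curve and lists the known results that we use.\\
Section \ref{sLoop} contains the loop equations and the a priori estimates.\\
Section \ref{sQuad} solves the loop equations and gives the expansion of all correlators.\\
Section \ref{sFree} gives the expansion of the free energy.\\
The a priori estimates are proved in Appendices \ref{aConc} and \ref{aDecay}.

\section{The spectral traces as a Cauchy model}\label{sModel}

Let $\Delta$ be a convex lattice polygon, with lattice points $j=(a_j,b_j)$. We fix
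\begin{itemize}
\item a set $\B$ of boundary lattice points containing all the vertices;
\item real numbers $c_j$, $j\in\B$, strictly concave along each edge;
\item a set $\I$ of $g\ge1$ interior lattice points.
\end{itemize}
Let $[\mathsf x,\mathsf y]=\ii\hbar$ on $L^2(\R)$, $k=\hbar/2\pi$ and $\mathsf E_j=e^{a_j\mathsf x+b_j\mathsf y}$. With the origin at an interior lattice point, define
\begin{equation}\label{defZ}
\mathsf O=\sum_{j\in\B}e^{kc_j}\mathsf E_j,\qquad
\det\Big(1+\sum_{j\in\I}\kappa_j\mathsf O^{-1}\mathsf E_j\Big)=\sum_{N\in\mathbb N^{\I}}Z(N)\,\kappa^N .
\end{equation}
The determinant is taken in the form domain $\mathcal H=\bigcap_{j\in\B}{\rm Dom}\,\mathsf E_j^{1/2}$, normed by $\mathsf O$. There $\mathsf O^{-1}\mathsf E_j$ is the positive operator representing the form of $\mathsf E_j$. It is of trace class by (\ref{tail}).

\begin{remark}\rm
When $\B\cup\I$ contains all lattice points, (\ref{defZ}) is the determinant of \cite{CGM}, with logarithms of the masses proportional to $\hbar$ as in \cite{KMZ}. Strict concavity says that the masses on one edge are distinct, and it is no condition on a primitive edge. A smaller $\I$ sets some $N_j$ to zero. If $\B$ consists of the vertices of a triangle, we get the three-term operators of \cite{KM,MZ} with integer exponents.
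\end{remark}

Lattice translations and $SL_2(\mathbb Z)$ replace our family of forms by an isomorphic one. So we may assume that $j\mapsto b_j$ is injective on $\Delta\cap\mathbb Z^2$, with minimum $0$ and maximum $m$. This is the choice of a generic framing. Let $\B'$ be $\B$ without its lowest and highest points, and put
$$
\mathbb S=\{z=u+\ii\theta:\ 0<\theta<\pi m\},\qquad \Gamma_j=\R+\ii\pi b_j,\qquad \Gamma=\bigcup_{j\in\B'\cup\I}\Gamma_j .
$$
We call $\Gamma_j$ a $\B'$-line or an $\I$-line according to $j$.

For a wave function $\phi$ put $\psi(z)=\overline{\phi(k\bar z)}$. The form of $\mathsf E_j$ is then $k\int_{\Gamma_j}e^{ka_ju}|\psi|^2\dd u$. Let $V$ be the harmonic function, affine in $u$ and in $\theta$, that equals $a_ju+c_j$ on the two edges $\Gamma_j$ of $\mathbb S$. Set
\begin{equation}
\ell=a_ju+c_j-V\quad\text{on }\Gamma_j ,
\end{equation}
where the $c_j$ with $j\in\I$ are arbitrary for now. Multiply $\psi$ by an entire function of modulus $e^{kV/2}$. By the Paley--Wiener theorem, $\mathcal H$ becomes the space of $\psi$ in the Hardy space $H^2(\mathbb S)$ with finite norm
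\begin{equation}\label{norm}
\|\psi\|_w^2=\int_{\partial\mathbb S}|\psi|^2\dd u+\int_\Gamma w|\psi|^2\dd u ,
\end{equation}
where $w=e^{k\ell}$ on the $\B'$-lines and $w=0$ on the $\I$-lines. Let $K_w$ be the reproducing kernel of (\ref{norm}). Fredholm's expansion gives
\begin{equation}\label{Fred}
e^{kc\cdot N}Z(N)=\frac1{N!}\int\det[K_w(z_l,z_{l'})]\prod_le^{k\ell(z_l)}\dd u_l ,
\end{equation}
with $N_j$ points on each $\I$-line, $N!=\prod N_j!$ and $c\cdot N=\sum_{\I}c_jN_j$.

We will not need a formula for $K_w$. For zero weight, the Fourier transform gives $K_0(z,z')=\ii/(4\pi m\sinh\frac{z-\bar z'}{2m})$, and Cauchy's determinant gives
\begin{equation}\label{Cauchy}
\det[K_0(z_l,z_{l'})]=\prod_lK_0(z_l,z_l)\ e^{-\sum_{l\ne l'}G(z_l,z_{l'})},\qquad
G(z,z')=-\log\left|\frac{\sinh\frac{z-z'}{2m}}{\sinh\frac{z-\bar z'}{2m}}\right| .
\end{equation}
The factor $K_0(z,z)$ is constant on each line. The kernel $G$ is the Green function of $\mathbb S$, and it decays like $e^{-|u-u'|/m}$. We write $G\sigma$ for the potential of a measure $\sigma$, $\E(\sigma,\sigma')=\iint G\,\dd\sigma\dd\sigma'$, and $\E(\sigma)=\E(\sigma,\sigma)\ge0$. In Section \ref{sLoop} the weight $w$ will be traded for particles on the $\B'$-lines.

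\section{The spectral curve}\label{sCurve}

\subsection{Harnack curves and the equilibrium measure}

Let $P(X,Y)$ have Newton polygon $\Delta$. Its Ronkin function $R(u,\eta)$ is the mean of $\log|P|$ over $|X|=e^u$, $|Y|=e^\eta$. We use three known facts.
\begin{itemize}
\item[(H1)] $R$ is convex. The components $E_j$ of the complement of the amoeba are convex and are labelled by distinct lattice points of $\Delta$. On $E_j$ one has $R=a_ju+b_j\eta+c_j$, and $c_j$ is called the intercept. The recession cone of $E_j$ is the normal cone of $\Delta$ at $j$ \cite{PR}.
\item[(H2)] If $P=0$ is a Harnack curve, possibly with isolated real nodes, the real locus divides its normalization into two halves. Each half projects bijectively to the interior of the amoeba. The function $R$ is $C^1$, and on one half
$z=u+\ii\pi R_\eta$ and $y=\eta-\ii\pi R_u$
are branches of $\log(\pm X)$ and $\log(\pm Y)$ \cite{MR,KOS,Pa}.
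\item[(H3)] The positions of the tentacles and the areas of the holes are global coordinates on Harnack curves \cite{KO}, \cite[\S\S3--4]{Ol}. Thus for each $t\in[0,\infty)^\I$ there is a Harnack polynomial $P_t$, continuous in $t$, with the following complement. The unbounded components are the $E_j$, $j\in\B$, with our intercepts $c_j$. The hole $E_j$, $j\in\I$, has area $4\pi^2t_j$, and there are no other holes.
\end{itemize}
The normalization $\Sigma_t$ of $P_t=0$ is the mirror curve. The maximal conifold point is $t=0$, and $\Sigma_0$ is a sphere. From now on $t=N/k$, and for $j\in\I$ we take
\begin{equation}
c_j=c_j(t)=\min_{u,\eta}\,(R-a_ju-b_j\eta).
\end{equation}
This is the intercept of the hole, and it is continuous on the closed orthant.

Let $S_j\subset\Gamma_j$ consist of the points whose real part lies in the projection of $\overline{E_j}$ to the $u$-axis. By (H1) it is a compact interval for $j\in\I$ and a half-line for $j\in\B'$. Put $S=\bigcup S_j$ and $\Omega=\mathbb S\setminus S$. We call the finite endpoints $\alpha$ of these slits the {\it tips}.

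For fixed $u$, $R_\eta$ increases continuously from $0$ to $m$. It increases strictly inside the amoeba, since $z$ is holomorphic and not constant. Hence $z$ maps the half curve conformally onto $\Omega$. Define
$$
U(u+\ii\theta)=\min_\eta\big(R(u,\eta)-\theta\eta/\pi\big)-V(u+\ii\theta).
$$
By (H2), $-\partial_z(U+V)=y/2\pi\ii$ on $\Omega$, so $U$ is harmonic there. It is continuous, has polynomial growth, and vanishes on $\partial\mathbb S$. Across $S_j$ the derivative $\partial_\theta U$ drops by $4\pi\rho$, where $4\pi^2\rho(u)$ is the vertical width of $E_j$. Therefore
\begin{equation}\label{equil}
U=2G\mu,\quad \mu=\rho\,\dd u,\qquad \zeta:=U-\ell=\min_\eta(R-a_ju-b_j\eta-c_j)\ge0\quad\text{on }\Gamma_j .
\end{equation}

\subsection{Moduli of the model}

We will have to deform these data away from algebraic curves. We call $(S,\rho,\zeta)$ {\it admissible} if the slits have the shapes above and the following hold.
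\begin{itemize}
\item[(i)] $\rho$ is smooth and positive inside $S$ and zero outside, with mass $t_j$ on $S_j$, $j\in\I$. The function $\zeta$ is smooth and positive on $\Gamma\setminus S$ and zero on $S$.
\item[(ii)] Near a tip, $\pi\rho$ on $S$ and $|\zeta'|/2$ off $S$ both equal $|z-\alpha|^{1/2}\gamma_\alpha(z)$, with $\gamma_\alpha$ analytic and positive.
\item[(iii)] At each end of each line, $\rho$ and $\zeta$ are affine up to terms that decay exponentially with all derivatives. Moreover either $\rho$ is bounded away from zero there, or $\zeta\to\infty$.
\end{itemize}
For such data we {\it define} $\ell=2G\mu-\zeta$. By (ii) the singularities cancel, so $\ell$ is smooth, and analytic near the tips.

\begin{lemma}
The data (\ref{equil}) are admissible. Their affine asymptotes on the $\B'$-lines do not depend on $t$. The same holds at $t=0$ if the $\I$-lines are omitted.
\end{lemma}
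\begin{proof}
The convex set where $R=a_ju+b_j\eta+c_j$ equals $\overline{E_j}$, because $\nabla R$ is not constant on any open part of the amoeba. This gives (i). Near a tip, $y$ is holomorphic in $\sqrt{z-\alpha}$, and its odd part gives both expressions in (ii). Since $E_j$ is convex, $\rho$ is concave on $S_j$. This forces $\gamma_\alpha(\alpha)>0$ and bounds $\rho$ below at infinity. Since $\zeta$ is convex, it tends to infinity at the ends not covered by $S$.

Far away, $\Omega$ is a union of horizontal channels. In each of them $U$ is harmonic, of polynomial growth, and has the affine boundary values $\ell$, which do not depend on $t$. So $U$ is their linear interpolation up to exponentially small terms.
\end{proof}

\subsection{Multidifferentials and free energies}

Cut the cylinder $\mathbb C/2\pi\ii m\mathbb Z$ along $S$ and its mirror image $\bar S$. Glue each side of $S_j$ to the opposite side of $\bar S_j$ by translation, and add a point at each end. The resulting surface $\Sigma$ is the double of $\Omega$ and has genus $g$. The zeros of $\dd z$ are the tips. The local involution $p\mapsto p^*$ at a tip exchanges the points $z\pm\ii\pi b_j$.

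Let $B$ be the fundamental bidifferential normalized on the cycles $\mathcal A_j$ around the compact slits. Near each tip, let $\w_1^{(0)}=\dd\Phi$ be a holomorphic form with the same odd part as $-2\partial_zG\mu\,\dd z$. Nothing below depends on its even part.

For the data (\ref{equil}) we have $\Sigma=\Sigma_t$, and we may take $\w_1^{(0)}=y\,\dd z/2\pi\ii$. The $\mathcal A_j$ are then the ovals that shrink at $t=0$, and $\oint_{\mathcal A_j}\w_1^{(0)}=2\pi\ii t_j$. This is the maximal conifold frame.

Set $\w_2^{(0)}=B$ and, for $I=\{1,\dots,n\}$ and $2h+n\ge2$,
\begin{equation}\label{TR}
\w_{n+1}^{(h)}(q,p_I)=\sum_\alpha\Res_{p\to\alpha}\frac{\frac12\int_{p^*}^pB(q,\cdot)}{\w_1^{(0)}(p)-\w_1^{(0)}(p^*)}\,\mathcal Q'(p,p^*).
\end{equation}
Here $\mathcal Q'$ is obtained by omitting the terms containing $\w_1^{(0)}$ from
$$
\mathcal Q(p,p')=\w_{n+2}^{(h-1)}(p,p',p_I)+\sum_{h_1+h_2=h}\sum_{J\subset I}\w_{|J|+1}^{(h_1)}(p,p_J)\,\w_{n-|J|+1}^{(h_2)}(p',p_{I\setminus J}).
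$$
The free energies are
\begin{equation}\label{Fh}
F^{(h)}=\frac1{2-2h}\sum_\alpha\Res_\alpha\Phi\,\w_1^{(h)}\quad(h\ge2),\qquad
F^{(1)}=-\frac12\log\tau-\frac1{24}\sum_\alpha\log\gamma_\alpha(\alpha).
\end{equation}
The Bergman tau function is defined, up to a constant factor, by $\partial_\alpha\log\tau=\Res_{p\to\alpha}B(p,p^*)/\dd z$. Put $\mathsf c(z)=\frac1{2m}\coth\frac z{2m}$ and $B_0=-\mathsf c'(z-z')\dd z\dd z'$. We use the following standard properties.
\begin{itemize}
\item[(T1)] The forms (\ref{TR}) are symmetric and have poles only at the tips. Their residues and $\mathcal A$-periods vanish. In each variable, $(\w(p)+\w(p^*))/\dd z$ is holomorphic at the tips. So is $(\mathcal Q(p,p)+\mathcal Q(p^*,p^*))/\dd z^2$, where $B(p,p)$ is read as $(B-B_0)(p,p)$ \cite{EO,BEO}.
\item[(T2)] If the tips and the germs $\Phi$ vary, then $\dot F^{(h)}=\sum_\alpha\Res_\alpha\dot\Phi\,\w_1^{(h)}$ for $h\ge1$, with $\dot\Phi$ taken at fixed $z$ \cite[\S5]{EO}. The proof uses only these germs and Rauch's formula (see also \cite[App.~A]{CNST} and \cite[App.~C]{BPF}). Rauch's formula applies because $\Sigma$ changes only through the motion of the branch points.
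\item[(T3)] For the Gaussian curve of mass $t$ and $h\ge2$, $F^{(h)}=\frac{B_{2h}}{2h(2h-2)}t^{2-2h}$, where $B_{2h}$ is a Bernoulli number \cite{IKT}.
\item[(T4)] Suppose that a holomorphic family of curves acquires nodes and that $B$ has zero periods on the vanishing cycles. Then, away from the nodes, $B$ is holomorphic in the parameter and tends to the direct sum of the bidifferentials of the components \cite[Ch.~III]{Fay}.
\end{itemize}
We apply (T4) when the compact slits are $[-s,s]+\ii\pi b_j$ and $s\to0$. The limit consists of the sphere defined by the half-lines and, for each $j\in\I$, a sphere attached at $\pm\ii\pi b_j$. The latter is the double cover of the plane of $\xi=(z\mp\ii\pi b_j)/s$, branched at $\xi=\pm1$.

\section{Loop equations}\label{sLoop}

\subsection{Definitions}

Let $k$ be large and $L=(\log k)^2$. The letters $C,\varepsilon$ denote positive constants that may change from line to line. A quantity is {\it negligible} if it is $O(k^{-p})$ for every $p$. An example is $e^{-\varepsilon L}$.

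We consider admissible data of two kinds.
\begin{itemize}
\item[(I)] Data in a fixed compact family.
\item[(II)] Data obtained from such a family, with compact slits $[-1,1]+\ii\pi b_j$, by transporting $\mu$ and $\zeta$ under $\xi\mapsto u=s\xi$ on the $\I$-lines. Here $e^{-L}\le s\le1$. Distances, derivatives and vector fields on the $\I$-lines are then measured in $\xi$.
\end{itemize}
All estimates are uniform over these data.

We first make the data constant far away, and then cut them off. Let $\chi$ be smooth and nondecreasing, equal to $u$ for $|u|\le L$ and locally constant for $|u|\ge L+1$. On the $\B'$-lines put
$$
\tr=(\rho\circ\chi)\,\chi_0,\qquad \tz=\zeta\circ\chi+\chi_\infty .
$$
Here $\chi_0$ is a cutoff, equal to $1$ for $|u|\le L^2$ and to $0$ for $|u|\ge L^2+1$. The smooth function $\chi_\infty\ge0$ vanishes for $|u|\le L^2+1$ and equals $|u|-L^2$ for $|u|\ge L^2+2$. All three transitions have fixed profiles. On the $\I$-lines put $\tr=\rho$, $\tz=\zeta$. With $\tm=\tr\,\dd u$ and $\tl=2G\tm-\tz$, define
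\begin{equation}\label{gas}
\Z=\sum_{n}\frac1{n!}\int\det[K_0(z_l,z_{l'})]\prod_le^{k\tl(z_l)}\dd u_l .
\end{equation}
There are $n_j$ particles on $\Gamma_j$. For $j\in\I$ we fix $n_j=N_j=kt_j$, and for $j\in\B'$ we sum over $n_j\ge0$. Under the corresponding probability law let
$$
\M=\sum_l\delta_{z_l},\qquad\nu=\M-k\tm .
$$
The correlator $\C_n(f_1,\dots,f_n)$ is the joint cumulant of $\nu(f_1),\dots,\nu(f_n)$.

A {\it test function} of range $r$ is a smooth function on $\Gamma$, supported in $|u|\le rL$ and, on the $\I$-lines, within distance $1$ of $S$. A multilinear expression is $\tO(k^a)$ if for every $r$ there are $q,C$ such that it is bounded by $L^Ck^a\prod\|f_i\|_{C^q}$ on test functions of range $r$. By Fourier series, such a bound extends to test functions of several variables.

\subsection{A priori estimates}

The next two propositions are proved in the appendices.

\begin{proposition}\label{apriori}
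(a) Every $L^p$ norm of $\nu(f)$, $p<\infty$, is $\tO(k^{1/2})$.

(b) Every moment of $\M(1+\tz)$ is bounded by a power of $k$. Outside an event of negligible probability, $\tz\le k^{-1/4}$ at all particles.

(c) Let $f_1,\dots,f_n$ have range $r\ge2$, with $n\ge0$. If $f_0$ is a test function vanishing for $|u|\le(r+1)L$, then $\C_{n+1}(f_0,f_1,\dots,f_n)$ is negligible.
\end{proposition}

\begin{proposition}\label{compare}
Let $\Z_t$ be (\ref{gas}) for the data (\ref{equil}), and let $\Z_0$ be (\ref{gas}) for the data at $t=0$, with no particles on the $\I$-lines. Then $\log Z(N)+kc\cdot N-\log(\Z_t/\Z_0)$ is negligible.
\end{proposition}

By (b), the particles lie within $Ck^{-1/6}$ of $S$, up to negligible probability. A smooth function vanishing on $S$ is flat at the tips. Hence, up to negligible errors, $\C_n$ depends only on the restrictions of its arguments to $S$. This holds for all arguments bounded by $k^C(1+\tz)$ whose derivatives near $S$ are bounded by powers of $L$. Likewise, an argument decaying exponentially beyond $|u|=rL$ may be cut off at $(r+1)L$. We use these two remarks to treat such functions as test functions.

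\subsection{The equations}

For a test function $v$, viewed as a vector field along the lines, put
$$
D_v(z,z')=-\big(v(z)\partial_u+v(z')\partial_{u'}\big)G(z,z').
$$
This kernel is smooth, and $D_v(z,z)=v'(z)$. By (\ref{Cauchy}), integration by parts in (\ref{gas}) shows that $k\M(v\tl')+\M\otimes\M(D_v)$ has mean zero. Insert $\M=k\tm+\nu$. The term of order $k^2$ is $-k^2\tm(v\tz')=0$. The linear term is $k\nu(\Lambda v)$, where
\begin{equation}\label{master}
\Lambda v=v\tl'+2\int D_v(\cdot,z')\,\dd\tm(z')=-v\tz'+2G\big((v\tr)'\big).
\end{equation}
Repeat this with the extra weight $e^{\sum\lambda_i\M(f_i)}$, and differentiate once in each $\lambda_i$ at $0$. We obtain
\begin{equation}\label{loop}
\begin{split}
&k\,\C_{n+1}(\Lambda v,f_I)+\C_{n+2}(D_v,f_I)+\sum_{J\subset I}\big(\C_{|J|+1}(\cdot,f_J)\otimes\C_{n-|J|+1}(\cdot,f_{I\setminus J})\big)(D_v)\\
&\qquad+\sum_{i\in I}\C_n(vf_i',f_{I\setminus i})+\delta_{n,1}\,k\,\tm(vf_1')=0 .
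\end{split}
\end{equation}

\section{The quadratic master loop equation}\label{sQuad}

\subsection{The formal solution}

The resolvent of a point $z'\in\Gamma$ is the function $W_{z'}(z)=\mathsf c(z-z')-\mathsf c(z-\bar z')$ on the cylinder. For a distribution $\sigma$ on $\Gamma$ we define $W_\sigma$ by linearity.

Let $Q$ be holomorphic off $\Gamma\cup\bar\Gamma$, with at most power growth near these lines. Its two jumps are the distributions on $\Gamma$ given by
$$
[Q]^\pm=\frac1{2\pi\ii}\big(Q(u\pm\ii\pi b_j-\ii0)-Q(u\pm\ii\pi b_j+\ii0)\big)\quad\text{on }\Gamma_j .
$$
Equivalently, $[Q]^\pm(v)$ is the area integral $-\frac1\pi\int Q\,\bar\partial\tilde v$, where $\tilde v$ is an almost analytic extension of $v$ near $\Gamma$, respectively $\bar\Gamma$. Put $[Q]=[Q]^++[Q]^-$.

We have $[W_\sigma]^\pm=\pm\sigma$ and $-2\partial_uG(z,z')=W_{z'}(z)-W_{z'}(\bar z)$. Adding the four residues of $W_{z'}W_{z''}$ gives
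\begin{equation}\label{key}
2D_v(z',z'')=[W_{z'}W_{z''}](v).
\end{equation}
This is the analogue of the recombination of interaction terms in \cite{BPF}. By the area integral it extends to distributions in $z',z''$.

For $(h,n)\ne(0,1)$ define $W_n^{(h)}\prod\dd z_i=\w_n^{(h)}-\delta_{h,0}\delta_{n,2}B_0$ on the cut cylinder. In each variable $W_n^{(h)}$ is holomorphic off the slits and has power growth near them. It decays exponentially at the ends, since the forms are regular there. By the gluing and (T1), its two jumps are opposite.

Let $\C_n^{(h)}$ be the jump $[W_n^{(h)}]^+$ taken in every variable, and set $\C_1^{(0)}=0$. A function with no jumps that decays at both ends of the cylinder is zero. Applying this in one variable after another gives
\begin{equation}\label{rep}
W_n^{(h)}(z_1,\dots,z_n)=\C_n^{(h)}\big(W_\cdot(z_1),\dots,W_\cdot(z_n)\big).
\end{equation}
The distributions $\C_n^{(h)}$ are supported on $S^n$. They are $\tO(1)$, by (T4) in case (II). Since the $\mathcal A$-periods vanish, they annihilate any argument that is constant on each compact slit and zero on the half-lines. They also satisfy Proposition \ref{apriori}(c). Indeed the forms (\ref{TR}) decay exponentially in each variable, and $B-B_0$ decays exponentially in $|u-u'|$.

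\begin{lemma}\label{formal}
The formal series $\sum_hk^{2-2h-n}\C_n^{(h)}$ satisfy (\ref{loop}) at every order, with $\tm$ and $\tl$ held fixed.
\end{lemma}
\begin{proof}
By the area integral, every test function is a superposition of the functions $W_\cdot(p)$ with $p$ off the lines. So we may take $f_i=W_\cdot(p_i)$. Put $\beta_i(z)=-\mathsf c'(z-p_i)$, so that $f_i'(z)=\beta_i(z)-\beta_i(\bar z)$. For any $\sigma$, this identity and (\ref{key}) give
$$
\sigma(vf_i')=[\beta_iW_\sigma](v),\qquad
2\sigma(\Lambda v)=[2W_{\tm}W_\sigma](v)+\big([W_\sigma]^+-[W_\sigma]^-\big)(\tl'v).
$$
Insert these, together with (\ref{key}) and (\ref{rep}), in the coefficient of $k^{2-2h-n}$ in (\ref{loop}). The terms with $\beta_i$ restore $B$ from $B-B_0$, up to products that have no jump. Twice the coefficient is therefore the jump across the real axis, tested on $v$, of
\begin{equation}\label{QMLE}
\big(\mathcal Q(p,p)+\mathcal Q(p^*,p^*)\big)/\dd z^2,\qquad p=z+\ii\pi b_j,\quad p^*=z-\ii\pi b_j .
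\end{equation}
In this expression the values of $\w_1^{(0)}/\dd z$ at $p$ and $p^*$ are $Y^\pm=W_{\tm}(z\pm\ii\pi b_j)\pm\tl'/2$. Away from the tips only their boundary values are needed.

Off $S$ no factor has a jump. Inside $S$, on the support of $v$, the equation $(2G\tm)'=\tl'$ says that $Y^+(u\pm\ii0)=Y^-(u\mp\ii0)$. All other factors obey the same rule, because they live on $\Sigma$. So the two terms of (\ref{QMLE}) are exchanged across the slit, and their sum has no jump. Near a tip, $Y^\pm\dd z$ define a holomorphic form on $\Sigma$ with the prescribed odd part. Hence (\ref{QMLE}) is holomorphic there by (T1).
\end{proof}

\subsection{Inversion of the linear term}

A local perturbation draws charge in from infinity along the half-lines. For this reason $\Lambda$ can be inverted on test functions only up to a distant remainder.

\begin{lemma}\label{invert}
Let $f$ have range $r\ge2$. There are test functions $v,f_0$ of range $r+3$, all of whose norms are $\tO(1)$ in $f$, such that
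$$
\Lambda v=f+e+f_0+\text{negligible}\qquad\text{on }S .
$$
Here $e$ is constant on each compact slit and zero on the half-lines, and $f_0$ vanishes for $|u|\le(r+1)L$.
\end{lemma}
\begin{proof}
Let $\hat f$ be the bounded harmonic function on $\Omega$ that vanishes on $\partial\mathbb S$ and equals $f+e$ on both sides of $S$. Choose the constants $e_j$ so that the flux around each compact slit is zero. This is possible because the capacitance matrix is nondegenerate.

Let $A=\sup|f|$. The union of $[-A,A]$ and the intervals $[e_j-A,e_j+A]$ is connected. Otherwise a regular level curve of $\hat f$, at a value in a gap, would enclose some compact slits and carry nonzero flux. Hence $|\hat f|\le(2g+1)A$.

Boundary regularity now bounds all derivatives of $\hat f$ and of its harmonic conjugate. At a tip we use the coordinate $\sqrt{z-\alpha}$, after rescaling by $s$ in case (II). Beyond $|u|=rL$, $\hat f$ vanishes on the sides of each channel and so decays exponentially.

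Write $\hat f=2G\sigma$ with $\sigma$ supported on $S$. Let $\Psi$ be the primitive of $\sigma$ that vanishes at a tip of each slit. On a compact slit it vanishes at both tips, since the flux is zero. Up to a constant factor, $\Psi$ is the difference of the harmonic conjugate on the two sides of the slit. It is therefore a smooth odd function of $|z-\alpha|^{1/2}$. By (ii) and (iii), $\Psi/\tr$ is smooth on $S\cap\{|u|\le L^2\}$, with the required bounds.

Let $\chi_1$ be a cutoff that passes from $1$ to $0$ on $(r+2)L\le|u|\le(r+2)L+1$. Take $v=\chi_1\Psi/\tr$ on $S$, extended by a bounded extension operator. By (\ref{master}), on $S$,
$$
\Lambda v=\hat f+2G(\chi_1'\Psi)-2G\big((1-\chi_1)\sigma\big).
$$
The last term is negligible and decays exponentially. The middle term decays exponentially away from $|u|=(r+2)L$, and cutting it off gives $f_0$.
\end{proof}

\subsection{Topological expansion of the correlators}

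\begin{theorem}\label{corr}
For all $n\ge1$ and $H\ge0$,
$$
\C_n=\sum_{h=0}^Hk^{2-2h-n}\,\C_n^{(h)}+\tO(k^{-2H-n}).
$$
\end{theorem}
\begin{proof}
We use a bootstrap of the type in \cite{BG,BGK}. Let $d_n$ be the difference between $\C_n$ and the truncated sum. We show by induction on $p\le4H$ that $d_n=\tO(k^{(n-p)/2})$ for all $n$. For $p=0$ this follows from Proposition \ref{apriori}(a), since the truncated sums are $\tO(1)$.

Both the true and the formal correlators annihilate $e$, and both are negligible on $f_0$. By Lemma \ref{invert}, $d_{n+1}(f,f_I)$ therefore differs negligibly from $d_{n+1}(\Lambda v,f_I)$.

By Lemma \ref{formal}, the truncated sums satisfy (\ref{loop}) up to $\tO(k^{-2H})$. Subtract their equation from (\ref{loop}). Up to this error, $k\,d_{n+1}(\Lambda v,f_I)$ is a sum of values of $d_{n+2}$, of $d_n$, and of products of some $d_i$ with a true or truncated correlator in $n+2-i$ variables. Each of these is $\tO(k^{(n+2-p)/2})$. Dividing by $k$ gives the bound for $p+1$.

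Finally, take $H$ much larger than the order wanted and discard the extra terms.
\end{proof}

\section{Topological expansion of the free energy}\label{sFree}

\subsection{Variation with respect to the moduli}

Consider a smooth path of data of kind (I), along which the masses $t_j$ and the affine asymptotes on the $\B'$-lines are fixed. We also allow the path (II), with parameter $\log s$. A dot denotes the derivative at fixed $z$.

\begin{lemma}\label{vary}
The derivative of $\log\Z-k^2\E(\tm)-\sum_{h=1}^Hk^{2-2h}F^{(h)}$ is $O(L^Ck^{-2H})$.
\end{lemma}
\begin{proof}
The derivative of $\log\Z$ is $k^2\tm(\dot{\tl})+k\,\C_1(\dot{\tl})$. Since $\dot{\tz}=0$ on $S$, the first term is the derivative of $k^2\E(\tm)$. On $S$ the function $\dot{\tl}$ decays exponentially and differs negligibly from $f=\dot\ell=2G\dot\mu-\dot\zeta$. By Theorem \ref{corr} it remains to prove $\C_1^{(h)}(f)=\dot F^{(h)}$.

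The measure $\dot\mu$ has zero mass on each compact slit. So $W_{\dot\mu}$ has single valued bounded primitives $A^+$ on $\Omega$ and $A^-$ on its mirror image. We normalize them by
$A^+(z)-A^-(\bar z)=-2G\dot\mu(z)$.

Let $\w=\w_1^{(h)}$. By definition, $2\pi\ii\,\C_1^{(h)}(f)$ is the integral of $f\w$ along the sides of the slits and along small circles about the tips, where $f$ is analytic. Apply Cauchy's theorem to $A^\pm\w$ on the two halves of $\Sigma$ with these discs removed, and add. On the common boundary, $A^+-A^-$ equals $-f$ along the slits and $0$ along $\partial\mathbb S$. The integral along the sides thus becomes an integral over the circles, and
$$
\C_1^{(h)}(f)=\sum_\alpha\Res_\alpha A\,\w .
$$
Here $A=A^++f$ on one half and $A=A^-$ on the other. This function is holomorphic on $\Sigma$ near each tip, and its odd part is that of $\dot\Phi$. Even parts do not contribute, by (T1). Now (T2) gives the claim.
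\end{proof}

\subsection{Computing $F^{(h)}$ for $h\ge1$}

We join the data (\ref{equil}) to the following reference data. On the $\B'$-lines we take the data at $t=0$. On an $\I$-line we take $\rho=\frac{2t_j}\pi\sqrt{1-u^2}$ and $\zeta=4t_j\int_1^{|u|}\sqrt{\xi^2-1}\,\dd\xi$ for $1\le|u|\le2$, continued with linear growth.

The path has three parts. First we move the tips to their reference positions, transporting $\mu$ and $\zeta$ by compactly supported isotopies that are translations near the tips. Next we take convex combinations, which preserve admissibility when the tips are fixed. For $t$ in a compact subset of $(0,\infty)^\I$, these two parts stay in a compact family. Last, we contract the $\I$-lines as in (II), down to $s=e^{-L}$. The total length is $O(L)$.

We now evaluate $\Z$ at the end of the path. Its integrand, divided by $e^{k^2\E(\tm)}$, is
$$
\prod_lK_0(z_l,z_l)\ \exp\Big(-k\M(\tz)-\iint_{z\ne z'}G\,\dd\nu\,\dd\nu\Big).
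$$
By Proposition \ref{apriori}(b), we may assume that there are at most $k^C$ particles and that $|\xi|\le2$ on the $\I$-lines. (The first bound fails with negligible probability by Appendix \ref{aConc}.) The same restrictions are harmless in $\Z_0$ and in Gaussian matrix integrals.

For two points on the same $\I$-line,
$$
G=-\log|\xi-\xi'|-\log\big(2\pi sK_0(z,z)\big)+O(s).
$$
For points on different lines, replacing a point of an $\I$-line by $\ii\pi b_j$ changes $G$ by $O(s)$. These errors are negligible. Since $\nu$ has zero mass on each $\I$-line, that line decouples from all the others. The constant term contributes only through the omitted diagonal, and it turns $K_0(z,z)\dd u$ into $\dd\xi/2\pi$. What remains on each $\I$-line is the Gaussian integral divided by its planar part. Up to a negligible error,
\begin{equation}\label{end1}
\log\Z-k^2\E(\tm)=\log\Z_0-k^2\E(\tm_0)+\sum_{j\in\I}\log\mathcal G(N_j).
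\end{equation}
Here $\mathcal G(n)=(2\pi)^{-n/2}n^{-n^2/2}e^{3n^2/4}\prod_{i<n}i!$, and Barnes' expansion reads
\begin{equation}\label{Barnes}
\log\mathcal G(n)\sim-\frac1{12}\log n+{\rm const}+\sum_{h\ge2}\frac{B_{2h}}{2h(2h-2)}\,n^{2-2h}.
\end{equation}

On the side of the curve, the odd germs of $\w_1^{(0)}$ at the small slits do not depend on $s$ when written in $\xi$. Hence (T3) and (T4) give
\begin{equation}\label{end2}
F^{(h)}=F^{(h)}(\Sigma_0)+\sum_{j\in\I}\frac{B_{2h}}{2h(2h-2)}\,t_j^{2-2h}+O(s),\qquad h\ge2 .
\end{equation}
At the two tips of a small slit, $\gamma_\alpha(\alpha)=2\sqrt2\,t_js^{-3/2}$. The function $\tau$ does not depend on $t$. For one slit on a sphere, the defining residues give $\tau\propto s^{1/4}$, so (T4) gives $s\partial_s\log\tau=g/4+O(s)$. The terms in $\log s$ cancel in (\ref{Fh}), and
\begin{equation}\label{end3}
F^{(1)}=-\frac1{12}\sum_{j\in\I}\log t_j+{\rm const}+O(s).
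\end{equation}

Integrate Lemma \ref{vary} along the path and insert (\ref{end1})--(\ref{end3}). The Bernoulli terms and the terms $\log t_j$ cancel. With a constant $C_1$ independent of $t$ and $k$, we get
\begin{equation}\label{ratio}
\begin{split}
\log\frac{\Z_t}{\Z_0}={}&k^2\big(\E(\tm_t)-\E(\tm_0)\big)-\frac g{12}\log k+F^{(1)}(\Sigma_t)+C_1\\
&+\sum_{h=2}^Hk^{2-2h}\big(F^{(h)}(\Sigma_t)-F^{(h)}(\Sigma_0)\big)+O(L^Ck^{-2H}).
\end{split}
\end{equation}

\subsection{Computing $F^{(0)}$}

The measure $\mu_t-\mu_0$ decays exponentially. So $\E(\tm_t)-\E(\tm_0)-c(t)\cdot t$ differs negligibly from
$$
F^{(0)}(t):=\E(\mu_t-\mu_0,\mu_t+\mu_0)-c(t)\cdot t .
$$
Take two points $t_1,t_2$ of the closed orthant, and label their data by $1,2$. Put $\delta c=c(t_2)-c(t_1)$ and $\delta t=t_2-t_1$. By (\ref{equil}),
\begin{align*}
2\E(\mu_2-\mu_1,\mu_2+\mu_1)&=\mu_1(\zeta_2)-\mu_2(\zeta_1)+\delta c\cdot(t_1+t_2),\\
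0\le2\E(\mu_2-\mu_1)&=-\mu_1(\zeta_2)-\mu_2(\zeta_1)+\delta c\cdot\delta t .
\end{align*}
Both $\mu_1(\zeta_2)$ and $\mu_2(\zeta_1)$ are nonnegative. It follows that
$$
\Big|F^{(0)}(t_2)-F^{(0)}(t_1)+\tfrac12\big(c(t_1)+c(t_2)\big)\cdot\delta t\Big|\le\tfrac12\,\delta c\cdot\delta t .
$$
Since $c$ is continuous, we conclude that
\begin{equation}\label{F0}
\frac{\partial F^{(0)}}{\partial t_j}=-c_j(t),\qquad F^{(0)}(0)=0 .
\end{equation}
The number $c_j(t)$ is the mean of $\log|X^{-a_j}Y^{-b_j}P_t|$ over a torus above the hole $E_j$. This is the large radius period dual to $t_j$, so (\ref{F0}) is the special geometry relation that defines the conifold prepotential.

\subsection{The full expansion}

\begin{theorem}\label{main}
Let $\Delta$, $\B$, $(c_j)_{j\in\B}$ and $\I$ be as in Section \ref{sModel}, and let $k=\hbar/2\pi$. There is a constant $C_1$ such that, for every $H\ge1$ and as $k\to\infty$,
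\begin{equation*}
\begin{split}
\log Z(N)={}&k^2F^{(0)}(t)-\frac g{12}\log k+F^{(1)}(\Sigma_t)+C_1\\
&+\sum_{h=2}^Hk^{2-2h}\big(F^{(h)}(\Sigma_t)-F^{(h)}(\Sigma_0)\big)+O(k^{-2H}),
\end{split}
\end{equation*}
uniformly for $t=N/k$ in compact subsets of $(0,\infty)^\I$. Here $F^{(0)}$ is the prepotential (\ref{F0}), and the $F^{(h)}(\Sigma_t)$ are the free energies (\ref{Fh}) of the mirror curve in the maximal conifold frame.
\end{theorem}
\begin{proof}
Combine Proposition \ref{compare} with (\ref{ratio}) and (\ref{F0}). Using (\ref{ratio}) at order $H+1$ removes the power of $L$ from the error.
\end{proof}

\begin{remark}\rm
If the recursion is run with $y\,\dd z$ in place of $y\,\dd z/2\pi\ii$, then $k^{2-2h}$ is replaced by $(\ii g_s)^{2h-2}$ with $g_s=4\pi^2/\hbar$. This is the string coupling predicted in \cite{GHM}. For $h\ge2$ the theorem also determines the constants left free in (\ref{conj}): they are minus the free energies of the rational curve $\Sigma_0$.
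\end{remark}

\appendix

\section{Concentration of the gas}\label{aConc}

We prove Proposition \ref{apriori}(a),(b) by the usual smearing of charges (see \cite{RS}). Let $\sigma^\circ$ be the average of $\sigma$ over circles of radius $e^{-3L}$. Superharmonicity and Green's formula give
\begin{equation}\label{smear}
G(z,z')\ge\E(\delta_z^\circ,\delta_{z'}^\circ),\qquad \E(\delta_z^\circ)\le CL,\qquad
|\sigma(\phi)|^2\le\frac{\E(\sigma)}{2\pi}\int|\nabla\phi|^2
\end{equation}
for $\phi$ of compact support in $\mathbb S$. The potential of $\tm$, and of its restriction to any line, has Lipschitz constant at most $L^Ce^L$. Smearing therefore changes its integrals negligibly.

Let $|n|$ be the total number of particles, and put $\mathcal X=\E(\M^\circ-k\tm)+k\M(\tz)$. By (\ref{Cauchy}) and (\ref{smear}), the integrand of (\ref{gas}) is at most
$$
\exp\big(k^2\E(\tm)-\mathcal X+C|n|L\big).
$$
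We have $\tz\ge1$ for $|u|\ge2L^2$. Counting the other particles with a cutoff $\phi$ in (\ref{smear}) gives
\begin{equation}\label{count}
|n|\le L^C(k+\sqrt{\mathcal X})+\mathcal X/k .
\end{equation}
So the term $C|n|L$ is at most $\mathcal X/2$ plus $k$ times a power of $L$. Moreover $\sum_n\frac1{n!}\int e^{-k\M(\tz)/4}\le e^{L^C}$. Hence
$\Z\,\langle e^{\mathcal X/4}\rangle\le e^{k^2\E(\tm)+kL^C}$.

For a lower bound, keep only the term $n_j=\lfloor k\tm(\Gamma_j)\rfloor$. Apply Jensen's inequality with independent particles of laws $\hat\mu_j=\tm|_{\Gamma_j}/\tm(\Gamma_j)$. Their densities are at most $e^{CL}$, so $\Z\ge e^{k^2\E(\tm)-kL^C}$. Therefore
$$
{\rm Prob}(\mathcal X>kL^C+x)\le e^{-x/4}.
$$
With (\ref{count}) this gives the moment bound in (b), and $|n|\le kL^C$ outside an event of negligible probability. It also gives (a), by (\ref{smear}). Indeed a test function extends to $\mathbb S$ with Dirichlet integral at most $L^C\|f\|_{C^1}^2$ and gradient at most $Ce^L\|f\|_{C^1}$.

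For the last assertion of (b), fix $n$ and remove one particle of $\Gamma_j$, leaving the measure $\M'$. Call $\M'$ good if $\E(\M'^\circ-k\tm)\le kL^C$. For $C$ large, all such $\M'$ are good outside an event of negligible probability. Given $\M'$, the density of the removed particle is proportional to $e^{k\tl-2G\M'}$. If $\M'$ is good, (\ref{smear}) and the Cauchy--Schwarz inequality for $\E$ give
$$
k\tl-2G\M'\le-k\tz+\sqrt k\,L^C,\qquad \int(k\tl-2G\M')\,\dd\hat\mu_j\ge-\sqrt k\,L^C .
$$
By Jensen's inequality, the second bound makes the normalizing integral at least $e^{-\sqrt kL^C}$. So the conditional probability that $\tz>k^{-1/4}$ at this particle is at most $e^{-k^{2/3}}$. A union bound over the particles completes the proof.

\section{Decay of correlations}\label{aDecay}

\subsection{The determinantal background}

Let $w\ge0$ be an integrable weight on the $\B'$-lines, and let $T:H^2(\mathbb S)\to L^2(\Gamma)$ be the map $\psi\mapsto\sqrt w\,\psi$. The gas on these lines with weight $w$ has partition function
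$$
\Theta(w)=\sum_n\frac1{n!}\int\det[K_0(z_l,z_{l'})]\prod_l w(z_l)\,\dd u_l=\det(1+T^*T).
$$
It is determinantal \cite{So}, with kernel $\Pi=T(1+T^*T)^{-1}T^*=\sqrt w\,K_w\sqrt w$. For a configuration $\mathbf z$ on the $\I$-lines put $\phi_{\mathbf z}=2\sum_lG(z_l,\cdot)$. Fredholm's formula for minors and (\ref{Cauchy}) give
\begin{equation}\label{minor}
\det K_w(\mathbf z)=\det K_0(\mathbf z)\ \Theta(we^{-\phi_{\mathbf z}})/\Theta(w).
\end{equation}
A weight that is not integrable is first truncated to a bounded interval. The estimates below are uniform in this interval. The kernels converge to $K_w$ as it grows, by monotone convergence of the forms (\ref{norm}).

\begin{lemma}\label{decay}
The mean number of particles in a unit interval $A\subset\Gamma$ satisfies
$$n(A)\le C\big(1+\sup\nolimits_A\log^+w\big).$$
Let $|f_i|\le1$ be supported in unit intervals $A_1,\dots,A_p$, and let $D$ be the diameter of their union. Then the joint cumulant of the $\M(f_i)$ is bounded by $C_p\,e^{-\varepsilon D/p}\max_in(A_i)$. The constants do not depend on $w$.
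\end{lemma}
\begin{proof}
Replacing $w$ by $w1_A$ increases $K_w(z,z)$. For that weight the $i$-th eigenvalue of $T^*T$ is at most $Ce^{-\varepsilon i}\sup_Aw$, because $K_0$ is analytic near $A\times A$. Summing $\lambda/(1+\lambda)$ over these eigenvalues gives the first bound.

For the second bound we adapt the argument of Combes and Thomas \cite{CT}. For $j\in\B$ let $T_j$ be the weighted restriction to $\Gamma_j$, with weight $1$ on the edges of $\mathbb S$. Put
$$
Q_\lambda=\sum_{j\in\B}e^{-2\pi\lambda b_j}T_j^*T_j,\qquad\text{so that }Q_0=1+T^*T .
$$
For real $\lambda$, multiplication by $e^{\ii\lambda z}$ is invertible on $H^2(\mathbb S)$ and pulls the form $Q_0$ back to $Q_\lambda$. Hence the blocks of $\Pi$ satisfy
$$
T_jQ_0^{-1}T_{j'}^*=e^{-\pi\lambda(b_j+b_{j'})}\,e^{\ii\lambda u}\,T_jQ_\lambda^{-1}T_{j'}^*\,e^{-\ii\lambda u}.
$$
For small complex $\lambda$,
$$\|Q_0^{-1/2}Q_\lambda Q_0^{-1/2}-1\|\le\max_j|e^{-2\pi\lambda b_j}-1|\le\tfrac12 ,$$
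so $T_jQ_\lambda^{-1}T_{j'}^*$ is analytic, with norm at most $2$. Multiply the identity by $1_A$ and $1_{A'}$ and continue it to $\lambda=\pm\ii\varepsilon$. This gives
$$
\|1_A\Pi1_{A'}\|\le Ce^{-\varepsilon\,{\rm dist}(A,A')}.
$$
Since $\Pi\ge0$, the trace norm of the same operator is at most $\sqrt{n(A)n(A')}$.

The cumulant is a finite combination of traces ${\rm tr}(f_{J_1}\Pi\cdots f_{J_q}\Pi)$, where the $J_i$ partition $\{1,\dots,p\}$ and $f_J=\prod_{i\in J}f_i$. For large $D$, a nonzero trace has two consecutive factors whose supports are at distance at least $D/p-C$. We use the operator norm for that link and the trace norm for another one.
\end{proof}

Summing over pairs of unit intervals gives the following consequence.
\begin{itemize}
\item[$(*)$] Let $J\subset[-L^2,L^2]$ be an interval. Suppose that $\log^+w$ and $|\phi|$ are at most $k^2(1+|u|)$, that $\phi$ is negligible within distance $L/2$ of $J$, and that $|\phi_1|\le k^2e^{-\varepsilon\,{\rm dist}(u,J)}$. Then the covariance of $\M(\phi)$ and $\M(\phi_1)$ is negligible.
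\end{itemize}
This covariance is the derivative of $\langle\M(\phi_1)\rangle$ along the weights $we^{\lambda\phi}$. So replacing $w$ by $we^\phi$ changes $\langle\M(\phi_1)\rangle$ negligibly.

\subsection{Proof of Proposition \ref{apriori}(c)}

Condition on the particles $\mathbf z$ of the $\I$-lines. By (b) we may assume that they stay in a fixed bounded set. The other particles form the gas above, with $w=e^{k\tl-\phi_{\mathbf z}}$ and $0\le\phi_{\mathbf z}\le Cke^{-|u|/m}$.

By Lemma \ref{decay}, every conditional cumulant containing $f_0$ and another $f_i$ is negligible. All other conditional cumulants are bounded by powers of $k$. It therefore suffices to show that the conditional mean of $\nu(f_0)$ is negligible. Then every moment containing $\nu(f_0)$ once is negligible, and so is $\C_{n+1}$.

We may assume that $f_0$ is supported in $u>0$. On $L+1\le u\le L^2$, the functions $\tr$ and $\tz$ take constant values $\rho_j$ and $\zeta_j$ on each $\B'$-line. One of the two is zero and the other is at least $\varepsilon$. Let $\mu^\infty$ have the densities $\rho_j$ on the whole lines, and put $\ell_j^\infty=2G\mu^\infty-\zeta_j$ on $\Gamma_j$. Then $\log w-k\ell^\infty$ is negligible on $2L\le u\le L^2/2$. By $(*)$ we may compute the mean of $\M(f_0)$ with the constant weights $e^{k\ell_j^\infty}$.

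For these weights the Fourier transform diagonalizes (\ref{norm}). With $\ell^\infty=0$ on the edges of $\mathbb S$, the density of particles on $\Gamma_j$ is
\begin{equation}\label{Fermi}
\frac1{2\pi}\int_\R\frac{e^{k\ell_j^\infty-2\pi b_jp}}{\sum_{j'\in\B}e^{k\ell_{j'}^\infty-2\pi b_{j'}p}}\,\dd p .
\end{equation}
The function $2G\mu^\infty$ is concave and piecewise linear in $\theta$, and its slope drops by $4\pi\rho_j$ at $\pi b_j$. If $\zeta_j\ge\varepsilon$, the term $j$ is always smaller than the denominator by a factor $e^{-\varepsilon k}$, and (\ref{Fermi}) is negligible.

If $\rho_j\ge\varepsilon$, the term $j$ is the largest on an interval of $p$ of length $2\pi k\rho_j$. Near each end of this interval only two terms compete, up to exponentially small errors. There the integrand is a Fermi function, whose difference from a step function is odd and integrates to zero. In both cases (\ref{Fermi}) equals $k\rho_j$ up to a negligible error. This proves (c).

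\subsection{Proof of Proposition \ref{compare}}

Now let $w=e^{k\ell}$ as in (\ref{norm}), and let $j\in\I$. Let $j',j''$ be the ends of one of the two edges of $\Delta$ that meet the horizontal line through $j$. The Hardy space bound in the strip between $\Gamma_{j'}$ and $\Gamma_{j''}$ gives $K_w(z,z)\le Ce^{-k\ell_*(z)}$ on $\Gamma_j$, where $\ell_*$ interpolates $\ell$ linearly between those two lines. The slope of $\ell_*-\ell$ along $\Gamma_j$ is positive for the right edge and negative for the left edge. Hence
\begin{equation}\label{tail}
e^{k\ell(z)}K_w(z,z)\le Ce^{k(C-\varepsilon|u|)}\quad\text{on the $\I$-lines}.
\end{equation}

Write $Z_c(N)$ for the integral (\ref{Fred}). By positivity, $\det K_w(z,\mathbf z)\le K_w(z,z)\det K_w(\mathbf z)$. So the configurations with a particle of $\Gamma_j$ in $|u|>u_*$ contribute at most $e^{k(C-\varepsilon u_*)}Z_c(N-\mathbf e_j)$. On the other hand, (\ref{minor}) gives
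$$
\frac{\det K_w(z,\mathbf z)}{\det K_w(\mathbf z)}=K_0(z,z)\,e^{-\phi_{\mathbf z}(z)}\,\big\langle e^{-2G\M(z)}\big\rangle ,
$$
where the mean refers to the weight $we^{-\phi_{\mathbf z}}$. For $0\le u\le1$, Lemma \ref{decay} gives $\langle G\M(z)\rangle\le Ck$. Also $\int_0^1\phi_{\mathbf z}\,\dd u\le Ck$. Jensen's inequality then yields $Z_c(N)\ge e^{-Ck}Z_c(N-\mathbf e_j)$.

So for a large constant $u_*$ we may restrict (\ref{Fred}) to $|u_l|\le u_*$, with negligible relative error. By Proposition \ref{apriori}(b), the same holds for the particles of the $\I$-lines in $\Z_t$.

Let $\tilde w=e^{k\tl}$ on the $\B'$-lines. By (\ref{minor}), $\Z_t/\Theta(\tilde w)$ is the integral (\ref{Fred}) with $\tilde w,\tl$ in place of $w,\ell$. The function $\phi=k(\tl-\ell)$ is negligible for $|u|\le L/2$ and is at most $kL^C(1+|u|)$ everywhere. Moreover
$$
\log\frac{\Theta(we^{-\phi_{\mathbf z}})}{\Theta(w)}=-\int_0^1\langle\M(\phi_{\mathbf z})\rangle_{we^{-\lambda\phi_{\mathbf z}}}\,\dd\lambda .
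$$
By $(*)$ with $J=\{0\}$, this changes negligibly when $w$ is replaced by $\tilde w$, uniformly for $|u_l|\le u_*$. Thus $\log Z_c(N)-\log(\Z_t/\Theta(\tilde w))$ is negligible.

It remains to compare $\Theta(\tilde w)$ with $\Z_0$. On the $\B'$-lines $\ell$ does not depend on $t$, and $\tl-\ell$ depends only on the data of these lines in $|u|\ge L$. There the data at $t$ and at $0$ differ by $O(e^{-\varepsilon|u|})$. So the logarithms of the two weights differ by a uniformly negligible function. Along the interpolation between them, the mean number of particles is bounded by a power of $k$. This follows from Lemma \ref{decay} for $|u|\le2L^2$, and from $K_w\le K_0$ beyond. Hence $\log\Theta(\tilde w)-\log\Z_0$ is negligible, which completes the proof.

\end{document}
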